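\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\JS}{\operatorname{JS}}
\newcommand{\tm}{\tilde\mu}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\bw}{\mathbf w}

\begin{document}

\title[The separation threshold for dimension drop]{The separation threshold for dimension drop in conformal graph directed Markov systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact amount of separation that prevents dimension drop for Gibbs states of overlapping $C^{1+\alpha}$ systems on the line. If distinct compositions of length $n$ send a typical point of the limit set to points at least $2^{-L(n)}$ apart, and $\sum1/L(n)=\infty$, then the dimension is $\min\{1,h/\chi\}$. For every non-decreasing $L$ with $\sum1/L(n)<\infty$ this fails for some $C^\infty$ system. We deduce that the theorems of Hochman and Rapaport on exponentially separated systems hold for $C^\infty$ maps, and that Bowen's formula holds on an open and dense set of $C^\infty$ iterated function systems.
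\end{abstract}

\maketitle

\section{Introduction}

The dimension theory of conformal systems grew out of thermodynamic formalism (see \cite{Bo}, \cite{MU}). Under the open set condition, a Gibbs state has dimension equal to its entropy divided by its Lyapunov exponent. Bowen's formula follows from this, and so does the lower bound in the multifractal analysis with balls of Roy and Urba\'nski \cite{RU}. Much later work asks what can replace the open set condition. Transversality gives an answer for almost every member of suitable families \cite{SSU}. For individual systems, Hochman \cite{Ho} proved that exponential separation suffices when the maps are similarities of the line. This was extended to M\"obius maps in \cite{HS}, to real-analytic maps by Rapaport \cite{Ra}, and to holomorphic maps in \cite{FR}. Exponential separation is typical among analytic systems \cite{BKT}, \cite{Ka}. For similarities of the line, the absence of exact overlaps is now known to suffice \cite{OA}, \cite{KK}.

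Our setting is the usual one for conformal systems on the line. We have finitely many $C^{1+\alpha}$ contractions $\f_e$ of an interval, an incidence matrix, and a Gibbs state with entropy $h$ and Lyapunov exponent $\chi$. The projection $\mu$ of the Gibbs state satisfies $\HD(\mu)\le\min\{1,h/\chi\}$, and we speak of dimension drop when the inequality is strict. For a point $y$ of the limit set, let $\Delta_n$ be the least distance between the images of $y$ under two distinct admissible words of length $n$.

The results on individual systems quoted above all require analytic maps. The difficulty of treating $C^{1+\alpha}$ maps is discussed in \cite[Section 4]{AKT}, and \cite{BKT} points out that the known method fails even for $C^\infty$ maps. To our knowledge, it was not known whether $\Delta_n\ge c^n$ excludes dimension drop in either class.

We shall prove that it does, and we shall find the precise threshold. There is no dimension drop if $\Delta_n\ge2^{-L(n)}$ with probability bounded away from zero, where
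\[
\sum_{n}\frac1{L(n)}=\infty .
\]
Conversely, whenever $L$ is non-decreasing and the series converges, some $C^\infty$ system has dimension drop although $\Delta_n\ge 2^{-L(n)}$ with probability tending to one. Thus separation at rate $2^{-n\log n}$ is enough, and separation at rate $2^{-n(\log n)^{1+\e}}$ is not.

The general plan is Hochman's: entropy of the words at fine scales must increase the entropy of $\mu$. We need this with errors that are summable over dyadic ranges of scales, so in place of his inverse theorem we use an explicit matching of words. Measuring fine-scale entropy by a sum of local quantities is in the spirit of \cite{OA} and \cite{KK}, and the independent random refinements in Lemma~\ref{match} are borrowed from \cite{KK}. The entropy inequality of those papers relies on commutativity and is not used here.

The paper is arranged as follows. Section~\ref{prel} fixes the setting, and Section~\ref{ent} contains three lemmas on entropy. In Section~\ref{main} we prove that divergence of the series excludes dimension drop (Theorem~\ref{sep}). In Section~\ref{opt} we prove that this condition is optimal (Theorem~\ref{sharp}). Section~\ref{app} is devoted to $C^\infty$ systems. There we extend Rapaport's theorem to them and show that its hypothesis holds on an open and dense set. We then derive Bowen's formula, also for infinite alphabets, and the multifractal analysis over the whole limit set for $0<q\le1$.

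\section{Preliminaries on Graph Directed Markov Systems and Gibbs States}\label{prel}

Let $E$ be a finite set and $A:E\times E\to\{0,1\}$ a primitive matrix. We write $E_A^n$ and $E_A^\infty$ for the admissible words of length $n$ and of infinite length, $[w]$ for cylinders, and $\sg$ for the shift. Let $X$ be a compact interval and $0<\alpha\le1$. A \emph{system} is a family $S=\{\f_e:X\to X\}_{e\in E}$ of $C^{1+\alpha}$ maps with $0<|\f_e'|<\lambda<1$. No separation is assumed. We call $S$ an iterated function system (IFS) if $A\equiv1$. A finite primitive graph directed Markov system on the line in the sense of \cite{MU} takes this form once its vertex intervals are placed disjointly in a larger interval and its maps are extended.

Let $\f_w=\f_{w_1}\circ\dots\circ\f_{w_n}$, let $\pi:E_A^\infty\to X$ be the coding map, and let $J=\pi(E_A^\infty)$. Logarithms are to base $2$, and $\rho(w)=-\log\|\f_w'\|$. Bounded distortion gives
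\begin{equation}\label{bd}
|\f_w'(x)|\asymp\|\f_w'\|,\qquad|\f_w'(x)-\f_w'(y)|\le C\|\f_w'\|\,|x-y|^\alpha .
\end{equation}
In particular $\rho(uv)=\rho(u)+\rho(v)+O(1)$. If $J$ is infinite, then
\begin{equation}\label{two}
\pi\{\eta:e\eta\in E_A^\infty\}\text{ has at least two points for every }e\in E.
\end{equation}
Indeed, if one of these sets were a point, then by primitivity and the injectivity of the maps every $\pi([e'])$ would be a point.

Let $\tm$ be the invariant Gibbs state of a H\"older potential, with entropy $h$ and Lyapunov exponent $\chi$, and let $\mu=\tm\circ\pi^{-1}$. Probabilities, expectations and entropies refer to $\om$ distributed according to $\tm$. Unless otherwise indicated, constants depend only on $S$ and $\tm$. Given $\om\in[w]$, let $\tm_w$ be the law of $\sg^{|w|}\om$, let $\nu_w$ be the law of $\pi\sg^{|w|}\om$, and let $\mu^w$ be the law of $\pi\om$. Thus $\mu^w=\nu_w\circ\f_w^{-1}$. The following facts are standard \cite{Bo}. Here $0<\theta<1$, and distances are in total variation.
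\begin{itemize}
\item[(G1)] $\tm[uv]\asymp\tm[u]\tm[v]$ whenever $uv$ is admissible.
\item[(G2)] $\|\tm_w\circ\sg^{-q}-\tm\|\le C\theta^q$. Also $\|\tm_w-\tm_{w'}\|\le C\theta^q$ if $w$ and $w'$ end with the same $q\ge1$ letters.
\item[(G3)] $\mathbb E\,(\rho(\om|_n)-\chi n)^2\le Cn$.
\end{itemize}
By \cite[Theorem 2.8]{FH}, $\mu$ is exact dimensional. We put $s=\HD(\mu)$, so that $s\le\min\{1,h/\chi\}$.

For $k\in\R$ and $Z$ in $\R$ or $\R^2$, let $[Z]_k$ be the half-open dyadic cell of side $2^{-\lfloor k\rfloor}$ containing $Z$. If $Z$ has law $\nu$, put $H_k(\nu)=H([Z]_k)$ and $H_{k,l}=H_l-H_k$ for $k\le l$. We use the following elementary properties freely.
\begin{itemize}
\item[(E1)] $H_{k,l}$ is concave in $\nu$, and $0\le H_{k,l}\le C(1+l-k)$.
\item[(E2)] If $|\psi(x)-\psi(y)|\asymp2^{-\rho}|x-y|$, then $H_{k+\rho}(\nu\circ\psi^{-1})=H_k(\nu)+O(1)$.
\item[(E3)] $|H_{k,l}(\nu)-H_{k,l}(\nu')|\le C\|\nu-\nu'\|(l-k)+C$.
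\end{itemize}
Write $\cH(k)=H_k(\mu)$. Exact dimensionality gives $\cH(k)=sk+o(k)$. By (G1), the mutual information of $\om|_n$ and $\sg^n\om$ is bounded. Together with (E2) and (G3), this gives
\begin{equation}\label{cond}
\sum_{w\in E_A^n}\tm[w]H_k(\mu^w)=\cH(k-\chi n)+O(\sqrt n).
\end{equation}
Finally, for $\eta\in E_A^\infty$ define
\[
\Delta_n(\eta)=\min\bigl\{|\f_u(\pi\eta)-\f_v(\pi\eta)|:u\ne v\in E^n,\ u\eta,v\eta\in E_A^\infty\bigr\}.
\]

\section{Entropy, Translations and Matchings}\label{ent}

The first lemma is a form of the uniform entropy dimension of \cite{Ho}.

\begin{lem}\label{unif}
For every $\e>0$ there is $C_\e$ such that $H_{k,k+R}(\mu^w)\le(s+\e)R+C_\e$ for all admissible $w$, all $k\in\R$ and all integers $R\ge1$.
\end{lem}

\begin{proof}
Fix $q\ge1$ and let $\eta$ have law $\tm_w$. Since $\pi\eta=\f_{\eta|_q}(\pi\sg^q\eta)$, the entropies of $\pi\eta$ and $\pi\sg^q\eta$ at any given level differ by $O(q)$. By (G2) and (E3),
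\begin{equation}\label{comp}
|H_{k,k+R}(\nu_w)-H_{k,k+R}(\mu)|\le C\theta^qR+Cq .
\end{equation}
For $t\ge0$, partition $E_A^\infty$ into cylinders $[w]$ with $\rho(w)=t+O(1)$. Concavity, (E2) and \eqref{comp} give
\[
H_{k+t,k+t+R}(\mu)\ge H_{k,k+R}(\mu)-C\theta^qR-Cq .
\]
Averaging over $t=0,R,2R,\dots$ yields $H_{k,k+R}(\mu)\le sR+C\theta^qR+Cq$. Now use \eqref{comp} and (E2) again, with $q$ large.
\end{proof}

As in \cite{Va}, it is convenient to average over translations. Put $\bar H_k(\nu)=\int_0^1H_k(\nu+t)\,dt=H_k(\nu)+O(1)$, and
\[
\JS_k(w,w')=\bar H_k\bigl(\tfrac12\mu^w+\tfrac12\mu^{w'}\bigr)-\tfrac12\bar H_k(\mu^w)-\tfrac12\bar H_k(\mu^{w'}).
\]
Let $\delta>0$ and $k\in\Z$. We say that $w,w'$ form a \emph{$(k,\delta)$-pair} if there are a number $D$ with $2^{-k}\le|D|<2^{1-k}$ and random variables $Z,Z'$ with laws $\mu^w,\mu^{w'}$ such that
\[
\mathbb P\bigl(|Z'-Z-D|>\delta2^{-k}\bigr)\le\delta .
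\]

\begin{lem}\label{gain}
If $s<1$, there are an integer $R$ and $\delta,c>0$ such that $\JS_{k+R}(w,w')-\JS_{k-R}(w,w')\ge c$ for every $(k,\delta)$-pair with $k\ge R$.
\end{lem}

\begin{proof}
Let $d_k(t)$ be the total variation distance between the distributions that $\mu^w+t$ and $\mu^{w'}+t$ induce on the cells of level $k$. The standard bounds for the Jensen--Shannon divergence give
\[
\tfrac12\int_0^1d_k(t)^2\,dt\le\JS_k(w,w')\le\int_0^1d_k(t)\,dt .
\]
The given coupling therefore shows that $\JS_{k-R}\le\delta+3\cdot2^{-R}$.

Let $R_0$ be large, $N=2^{R_0}$ and $c_1=1/(2NR_0)$. We claim that if $\delta,2^{-R}\le c_1$, then $d_{k+R}(t)\ge c_1$ for all $t$. Otherwise $\mu^{w'}$ and $\mu^w$ can be coupled within distance $2^{-k-R}$ with probability at least $1-c_1$. Gluing the two couplings and iterating gives a stationary Markov chain $Z_0,Z_1,\dots$ with marginal $\mu^w$ and
\[
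\mathbb P\bigl(|Z_{i+1}-Z_i-D|>2c_12^{-k}\bigr)\le2c_1.
\]
So with probability at least $1-1/R_0$ we have $|Z_i-Z_0-iD|\le2^{-k}$ for all $i\le N$. On this event the points $Z_1,\dots,Z_N$ meet $O(1)$ cells of level $k-R_0$, and each cell of level $k$ contains $O(1)$ of them. The expectation of their empirical measure is $\mu^w$. By concavity,
\[
H_{k-R_0,k}(\mu^w)\ge(1-1/R_0)(R_0-C),
\]
with $C$ absolute. For large $R_0$ this contradicts Lemma~\ref{unif}, which proves the claim. Hence $\JS_{k+R}\ge c_1^2/2$, and it suffices to take $\delta+3\cdot2^{-R}\le c_1^2/4$.
\end{proof}

Let $p$ be a probability measure on a finite set. A \emph{matching} for $p$ is a symmetric function $g\ge0$ such that $\sum_{w'}g(w,w')\le p(w)$ for all $w$. Its \emph{mass} is $\sum_{w,w'}g(w,w')$. We equip $\R^2$ with the maximum norm.

\begin{lem}\label{match}
Let $Z$ map the finite set to $\R^2$. Let $m_\kappa$ be the largest mass of a matching supported on pairs with $2^{-\kappa-1}<|Z(w)-Z(w')|\le2^{-\kappa}$. Then, for integers $k<l$ and an absolute constant $C$,
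\[
H_{k,l}(p\circ Z^{-1})\le C\sum_{\kappa=k}^lm_\kappa^{2/3}+C .
\]
\end{lem}

\begin{proof}
Let $\mathcal G_j$ be independent, uniformly translated square grids of mesh $2^{-j}$, and let $\mathcal P_j=\mathcal G_k\vee\dots\vee\mathcal G_j$. With entropies taken under $p\circ Z^{-1}$, the chain rule gives
\[
H_{k,l}\le\sum_{j=k}^{l-1}\mathbb E\,H(\mathcal G_{j+1}\mid\mathcal P_j)+C.
\]
Given $\mathcal P_j$, draw $w$ from $p$, and draw $w'$ from $p$ conditioned on the cell containing $Z(w)$. The law of $(w,w')$ is a matching, the pair is independent of $\mathcal G_{j+1}$, and $|Z(w)-Z(w')|\le2^{-j}$. So $\mathcal G_{j+1}$ separates the two points with probability
\[
t_j\le C\sum_{\kappa\ge j}2^{j-\kappa}m_\kappa .
\]
A cell of $\mathcal P_j$ meets at most nine cells of $\mathcal G_{j+1}$. If two independent samples from a law on nine points differ with probability $t$, then its largest atom has mass at least $1-t$, so its entropy is at most $Ct^{2/3}$. By Jensen's inequality,
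\[
\mathbb E\,H(\mathcal G_{j+1}\mid\mathcal P_j)\le Ct_j^{2/3}\le C\sum_{\kappa\ge j}2^{2(j-\kappa)/3}m_\kappa^{2/3}.
\]
Sum over $j$, using $m_\kappa\le1$ for $\kappa>l$.
\end{proof}

\section{Dimension of Gibbs states under a divergence condition}\label{main}

We follow the value and the derivative of a random composition together. With $Y_n=\pi\sg^n\om$, put
\[
\Theta_n(a,b)=H\bigl([\f_{\om|_n}(Y_n)]_{\chi n+a},\,[\f_{\om|_n}'(Y_n)]_{\chi n+b}\bigm|\sg^n\om\bigr).
\]
This is non-decreasing in $a$ and $b$. Let $\Theta_n(\ell)=\Theta_n((1+\alpha/2)\ell,\alpha\ell/2)$ and $\beta=\alpha/8$. Define also
\[
\Gamma(N,\ell)=H_{\chi N+\alpha\ell/4,\,\chi N+3\alpha\ell/4}(\mu)-H_{\alpha\ell/4,\,3\alpha\ell/4}(\mu)+C_0\sqrt N .
\]
By concavity and \eqref{cond}, we can fix $C_0$ so that $\Gamma(N,\ell)\ge\sqrt N$.

The next proposition is the main estimate. Lemma~\ref{match} loses a power when the matchings have small mass, and we recover this loss by using $K$ consecutive blocks at once.

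\begin{prop}\label{key}
Suppose that $J$ is infinite and $s<1$. Let $\ell$ be large enough and $\tau=\lceil\ell/\chi\rceil$. Let $n,K,N$ be positive integers with $(K-1)n\le\beta\tau$ and $Kn+\tau\le N\le\ell^2$. Then, for all $B\ge1$,
\[
\Theta_n((1+\beta)\ell)-\Theta_n(\ell)\le C(1+B/K)\,\Gamma(N,\ell)+C\ell B^{-2}.
\]
\end{prop}

\begin{proof}
Throughout, $\kappa$ runs over the integers from $\kappa_1=\lfloor\alpha\ell/4\rfloor$ to $\kappa_2=\lfloor3\alpha\ell/4\rfloor$.

\smallskip\noindent\emph{Step 1: matchings within one block.}
Fix $r=\tau+in$ with $0\le i<K$, so that $\ell\le\chi r\le(1+\beta)\ell+O(1)$. For $z\in E_A^r$, let $p_z(w)=\tm[wz]/\tm[z]$, a probability measure on words of length $n$. The \emph{type} of $w$ is $(w_1,\lfloor\rho(w)\rfloor)$. For $x\in\f_z(X)$ put
\[
Z_z(w,x)=2^{\lfloor\rho(w)\rfloor}\Bigl(\frac{\f_w(x)}{\|\f_z'\|},\ \f_w'(x)\Bigr).
\]
Fix $x_z\in\f_z(X)$ and write $Z_z(w)=Z_z(w,x_z)=(Z^1,Z^2)$. By \eqref{bd},
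\begin{equation}\label{lin}
Z_z(w,x)=\Bigl(Z^1+Z^2\,\frac{x-x_z}{\|\f_z'\|},\ Z^2\Bigr)+O(2^{-\alpha\rho(z)}).
\end{equation}
Call $z$ \emph{regular} if $\rho(z)\ge0.9\ell$. The error in \eqref{lin} is then $O(2^{-\kappa-0.15\alpha\ell})$ for all $\kappa$. By (G3), irregular words have total measure $O(1/\ell)$.

Take $w=\om|_n$ and $z=(\sg^n\om)|_r$. Given $\sg^n\om$, with $z$ regular, the cells $[Z_z(w)]_\kappa$ and $[Z_z(w,Y_n)]_\kappa$ determine each other up to $O(1)$ choices, by \eqref{lin}. Given also the type, the second cell amounts to knowing $\f_w(Y_n)$ at level $\rho(w)+\rho(z)+\kappa$ and $\f_w'(Y_n)$ at level $\rho(w)+\kappa$. Replacing $\rho(w)$ and $\rho(z)$ by $\chi n$ and $\chi r$ changes the entropy by $O(\sqrt N)$, by (G3). The type has entropy $O(1+\log n)$, and irregular $z$ contribute $O(n/\ell)=O(\sqrt N)$. Hence
\[
H\bigl([Z_z(w)]_\kappa\bigm|\text{type},\sg^n\om\bigr)=\Theta_n(\chi r+\kappa,\kappa)+O(\sqrt N).
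\]
Since $\beta+\alpha/4\le\alpha/2$, we have $\Theta_n(\chi r+\kappa_1,\kappa_1)\le\Theta_n(\ell)+O(1)$. Since $(1+\alpha/2)(1+\beta)\le1+3\alpha/4$, we have $\Theta_n(\chi r+\kappa_2,\kappa_2)\ge\Theta_n((1+\beta)\ell)-O(1)$. Conditioning on $z$ instead of $\sg^n\om$ can only increase entropy, so
\[
\Theta_n((1+\beta)\ell)-\Theta_n(\ell)\le H\bigl([Z_z(w)]_{\kappa_2}\bigm|[Z_z(w)]_{\kappa_1},\text{type},z\bigr)+C\sqrt N .
\]

For regular $z$, let $g_{\kappa,z}$ be a matching for $p_z$ of largest mass among those supported on pairs of equal type with $2^{-\kappa-1}<|Z_z(w)-Z_z(w')|\le2^{-\kappa}$. For irregular $z$, let $g_{\kappa,z}=0$. Denote the mass by $m_\kappa(z)$. Apply Lemma~\ref{match} to each type and use Jensen's inequality. Irregular words contribute $O(1)$, and we obtain
\begin{equation}\label{one}
\Theta_n((1+\beta)\ell)-\Theta_n(\ell)\le C\sum_\kappa\sum_{z\in E_A^r}\tm[z]\,m_\kappa(z)^{2/3}+C\sqrt N .
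\end{equation}

\smallskip\noindent\emph{Step 2: combining the blocks.}
For $0\le i<K$, write $\bw\in E_A^N$ as $u_iw_iz_i$ with $|w_i|=n$ and $|z_i|=\tau+in$. Fix $\kappa$ and put
\[
t_i=\frac{\sum_{w'}g_{\kappa,z_i}(w_i,w')}{p_{z_i}(w_i)}\in[0,1],\qquad\Pi_i=\prod_{j<i}(1-t_j).
\]
Then $\Pi_i$ depends only on $z_i$. For $\bw=\om|_N$ we have $\mathbb E(t_i\mid z_i)=m_\kappa(z_i)$. Thus
\[
P_\kappa:=\mathbb E(1-\Pi_K)=\sum_{i<K}\mathbb E\bigl(\Pi_i\,m_\kappa(z_i)\bigr).
\]
For $0\le m\le1$ we have $m^{2/3}\le Bm+B^{-2}$, and therefore $m^{2/3}\le(1-\Pi_i)+B\Pi_im+B^{-2}$. It follows that
\[
\frac1K\sum_{i<K}\mathbb E\,m_\kappa(z_i)^{2/3}\le(1+B/K)P_\kappa+B^{-2}.
\]
Averaging \eqref{one} over $i$, we see that it remains to prove
\begin{equation}\label{goal}
\sum_\kappa P_\kappa\le C\,\Gamma(N,\ell).
\end{equation}

Suppose that $\bw=uwz$ and $\bw'=uw'z$ in $E_A^N$ differ only in block $i$. Put
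\[
G_\kappa(\bw,\bw')=\tm[u]\,\tm[z]\,\Pi_i(z)\,g_{\kappa,z}(w,w'),
\]
and let $G_\kappa=0$ on all other pairs. This function is symmetric. Matched blocks have the same first letter, so exchanging them preserves admissibility. By (G1),
\begin{equation}\label{load}
\sum_{\bw'}G_\kappa(\bw,\bw')\asymp\tm[\bw]\sum_{i<K}\Pi_it_i=\tm[\bw](1-\Pi_K).
\end{equation}
In particular, $G_\kappa$ has total weight comparable to $P_\kappa$.

\smallskip\noindent\emph{Step 3: matched words are almost translates.}
Let $R,\delta$ be as in Lemma~\ref{gain}. We claim that there is a constant $q$ with the following property. If $G_\kappa(\bw,\bw')>0$, then for some word $v$ of length $q$, the words $\bw v$ and $\bw'v$ form a $(k,\delta)$-pair with $k=\rho(\bw)+\kappa+O(1)$.

Let $(d_1,d_2)=Z_z(w')-Z_z(w)$ and $\psi(\xi)=(\f_z(\xi)-x_z)/\|\f_z'\|$. The map $\psi$ is uniformly bounded and uniformly bi-Lipschitz on $X$. By \eqref{lin},
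\[
\f_{w'z}(\xi)-\f_{wz}(\xi)=2^{-\lfloor\rho(w)\rfloor}\|\f_z'\|\bigl(d_1+d_2\psi(\xi)+O(2^{-\kappa-0.15\alpha\ell})\bigr).
\]
Take the two points given by \eqref{two} for the last letter of $z$. Since $\max|d_j|\asymp2^{-\kappa}$, at one of them, say $\pi\eta$, we have $|d_1+d_2\psi(\pi\eta)|\asymp2^{-\kappa}$. Let $v=\eta|_q$. On $\f_v(X)$ the difference above is then constant up to a factor $1+O(\lambda^q+2^{-0.15\alpha\ell})$.

The sets $\f_{wz}(X)$ and $\f_{w'z}(X)$ lie in one interval of length $O(2^{-\rho(z)})$. On this interval $\f_u'$ is constant up to a factor $1+O(2^{-\alpha\rho(z)})$. By the mean value theorem,
\[
\f_{\bw'}-\f_{\bw}=D\bigl(1+O(\lambda^q+2^{-0.15\alpha\ell})\bigr)\ \text{ on }\f_v(X),\qquad|D|\asymp2^{-\rho(\bw)-\kappa}.
\]
Moreover $\|\tm_{\bw v}-\tm_{\bw'v}\|\le C\theta^\tau$ by (G2). The claim follows on taking $q$ and $\ell$ large. We make one choice of $v$ and $k$ for each unordered pair.

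\smallskip\noindent\emph{Step 4: summation over scales.}
Put
\[
I_k=\bar H_k(\mu)-\sum_{\mathbf x\in E_A^{N+q}}\tm[\mathbf x]\bar H_k(\mu^{\mathbf x}).
\]
This is non-decreasing in $k$, by concavity. Fix $k$, and place the weight $G_\kappa(\bw,\bw')$ on $(\bw v,\bw'v)$ for each pair of Step~3 that has this value of $k$. For a given $\bw$, only $O(1)$ values of $\kappa$ occur, and $\tm[\bw v]\asymp\tm[\bw]$. By \eqref{load}, a constant multiple of these weights is a matching $g$ for $\tm$ on $E_A^{N+q}$.

Hence $\mu$ is a mixture of the measures $\frac12(\mu^{\mathbf x}+\mu^{\mathbf x'})$, with weights $g(\mathbf x,\mathbf x')$, and of the measures $\mu^{\mathbf x}$, with the remaining weights. Concavity of $\bar H_{k+R}-\bar H_{k-R}$ and Lemma~\ref{gain} show that $I_{k+R}-I_{k-R}$ is at least a constant times the total weight of the pairs with scale $k$.

Sum over $k$ from $k_1=\lfloor\chi N\rfloor+\kappa_1$ to $k_2=\lfloor\chi N\rfloor+\kappa_2$. For a given $\bw$, only $O(1+|\rho(\bw)-\chi N|)$ values of $\kappa$ can give a scale outside this range. By \eqref{load} and (G3), the weight omitted in this way is $O(\sqrt N)$. Therefore
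\[
c\sum_\kappa P_\kappa-C\sqrt N\le2R\,(I_{k_2+R}-I_{k_1-R}).
\]
By \eqref{cond}, $I_k=\cH(k)-\cH(k-\chi N)+O(\sqrt N)$. This gives \eqref{goal}.
\end{proof}

The following theorem assumes no separation at all and allows exact overlaps.

\begin{thm}\label{fine}
If $\HD(\mu)<1$, there is a non-decreasing sequence of positive integers $L(n)$ with $\sum1/L(n)<\infty$ such that
\[
H\bigl([\pi\om]_{L(n)}\bigm|[\pi\om]_{\chi n},\ \sg^n\om\bigr)=o(n).
\]
\end{thm}

\begin{proof}
This is trivial if $J$ is finite, so let $J$ be infinite. Put $\Gamma(\ell)=\Gamma(2\lceil\ell/\chi\rceil,\ell)>0$. Then
\[
\Gamma(\ell)=\cH(a_1\ell)-\cH(a_2\ell)-\cH(a_3\ell)+\cH(a_4\ell)+O(\sqrt\ell),
\]
where $(a_1,a_2,a_3,a_4)=(2+3\alpha/4,\,2+\alpha/4,\,3\alpha/4,\,\alpha/4)$. Since $\cH(\ell)=O(1+\ell)$, a change of variables gives
\[
\int_1^x\cH(a\ell)\,\ell^{-2}d\ell=a\int_1^x\cH(\ell)\,\ell^{-2}d\ell+O_a(1).
\]
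As $a_1-a_2-a_3+a_4=0$, we conclude that $\int_1^\infty\Gamma(\ell)\ell^{-2}d\ell<\infty$. So the function $\Psi(x)=\int_1^x\Gamma(\ell)\ell^{-1}d\ell$ satisfies
\begin{equation}\label{psi}
\int_1^\infty\Psi(x)\,x^{-2}dx<\infty .
\end{equation}

Fix a small $\e>0$ and let $n$ be large. We consider three ranges of $\ell$.

For $\ell\ge n/\e$, apply Proposition~\ref{key} with $N=2\tau$ and $B=K=\lfloor\beta\tau/n\rfloor$. This gives $\Theta_n((1+\beta)\ell)-\Theta_n(\ell)\le C\Gamma(\ell)+Cn^2/\ell$. Integrate against $d\ell/\ell$ over $[n/\e,x]$ and use the monotonicity of $\Theta_n$. For all $x\ge1$ we obtain
\[
\Theta_n(x)\le\Theta_n(2n/\e)+C\Psi(x)+C\e n .
\]

For $\e n\le\ell\le2n/\e$, apply the proposition with $K=1$ and $N=n+\tau$. Here $\Gamma(N,\ell)=o(n)$, because $\cH(k)=sk+o(k)$. Since $B$ is arbitrary, $\Theta_n((1+\beta)\ell)-\Theta_n(\ell)=o(n)$. Finitely many such steps give $\Theta_n(2n/\e)=\Theta_n(\e n)+o(n)$.

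Finally, consider $\ell=\e n$. The value contributes at most $\cH(\chi n+2\e n)$ to $\Theta_n(\e n)$. Conditioning on $\lfloor\rho(\om|_n)\rfloor$ and using (G3), we see that the derivative contributes at most $\e n+O(\sqrt n)$.

Since $\e$ is arbitrary, the three estimates give, uniformly in $x\ge1$,
\[
H([\pi\om]_x\mid\sg^n\om)\le\Theta_n(x)\le s\chi n+o(n)+C\Psi(x).
\]
On the other hand, $H([\pi\om]_{\chi n}\mid\om|_n)=O(\sqrt n)$ by \eqref{cond}, and $\om|_n$ has bounded mutual information with $\sg^n\om$. Hence $H([\pi\om]_{\chi n}\mid\sg^n\om)=s\chi n+o(n)$.

Multiply $\Psi$ by a continuous function that increases slowly to infinity, so that the product $\tilde\Psi$ still satisfies \eqref{psi}. Let $L(n)=\lfloor\tilde\Psi^{-1}(n)\rfloor$. Then $\Psi(L(n))=o(n)$, and
\[
\sum_n\frac1{\tilde\Psi^{-1}(n)}=\int_1^\infty\#\{n:\tilde\Psi^{-1}(n)\le x\}\frac{dx}{x^2}\le\int_1^\infty\tilde\Psi(x)\frac{dx}{x^2}<\infty .
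\]
So $\sum1/L(n)<\infty$. As $L$ is non-decreasing, this also gives $L(n)/n\to\infty$. The cells of level $L(n)$ therefore refine those of level $\chi n$ for large $n$, and subtracting the two entropies proves the theorem.
\end{proof}

\begin{thm}\label{sep}
Let $S$ be a $C^{1+\alpha}$ system and $\tm$ a Gibbs state. If $\HD(\mu)<\min\{1,h/\chi\}$, then there is a non-decreasing $L$ with
\[
\sum_n\frac1{L(n)}<\infty\qquad\text{and}\qquad\tm\{\Delta_n\ge2^{-L(n)}\}\to0 .
\]
Consequently $\HD(\mu)=\min\{1,h/\chi\}$ under either of the following conditions.
\begin{itemize}
\item[(a)] $\liminf\tm\{\Delta_n\ge2^{-L'(n)}\}>0$ for some $L'>0$ with $\sum1/L'(n)=\infty$.
\item[(b)] $\limsup\tm\{\Delta_n\ge c^n\}>0$ for some $c>0$.
\end{itemize}
\end{thm}

\begin{proof}
Take $L$ from Theorem~\ref{fine}, and let $i_n\ge0$ be the conditional information whose mean is the entropy in that theorem. Thus $i_n/n\to0$ in probability. If $\Delta_n(\sg^n\om)\ge2^{-L(n)}$, then $\sg^n\om$ and $[\pi\om]_{L(n)}$ determine $\om|_n$. On this event,
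\[
i_n=-\log\mathbb P(\om|_n\mid\sg^n\om)+\log\mathbb P([\pi\om]_{\chi n}\mid\sg^n\om).
\]
By (G1) and the Shannon--McMillan--Breiman theorem, the first term is $hn+o(n)$ in probability. By exact dimensionality, some $2^{s\chi n+o(n)}$ cells of level $\chi n$ carry measure $1-o(1)$. So for each $\e>0$, the second term exceeds $-(s\chi+\e)n$ with probability tending to one. Since $h>s\chi$, the probability of the event must tend to zero.

For the last assertion, note that in case (a) we have $L'(n)\le L(n)$ for infinitely many $n$. In case (b), use $L(n)/n\to\infty$.
\end{proof}

\section{Optimality of the divergence condition}\label{opt}

\begin{thm}\label{sharp}
Let $L>0$ be non-decreasing with $\sum1/L(n)<\infty$, and let $M\ge100$ be even. There is a $C^\infty$ IFS on $[0,1]$ whose uniform Bernoulli measure $\tm$ satisfies
\[
\tm\{\Delta_n\ge2^{-L(n)}\}\to1,\qquad h/\chi=2,\qquad\HD(\mu)\le\HD(J)\le\frac{1.01}{\log M}.
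\]
\end{thm}

The maps will be small perturbations of copies of two similarities. The perturbation adds each letter to checksums stored far down the base $M$ expansion of the point. Checksums distinguish short words but occupy few digits. They are located by markers, a device familiar from the Rokhlin and Krieger lemmas.

\begin{proof}
Let $E=\{0,\dots,M^2-1\}$, and let $a(e)\in\{0,1\}$ be the parity of $e$. We shall take
\[
\f_e(x)=\frac{x+a(e)+e\,g(x)}M,\qquad g=\sum_{j\ge j_0}g_j .
\]

\smallskip\noindent\emph{Step 1: parameters.}
Put $\ell_j=100^j$ and $n_j=3j+\#\{n:L(n)\le3\ell_{j+1}\log M\}$. Exchanging the order of summation shows that $\sum n_j/\ell_j<\infty$. Choose integers $i_j\to\infty$ with $\sum100^{2i_j}n_j/\ell_j<\infty$, and put
\[
r_j=100^{-i_j}\ell_j,\qquad W_j=100^{-2i_j}\ell_j .
\]
Take $j_0$ so large that $M^{8\sum_{j\ge j_0}n_j/W_j}\le2^{1/100}$ and $i_j\ge1$ for $j\ge j_0$. Then $r_j$ and $W_j$ are powers of $100$, and $10n_j\le W_j\le r_j/100\le\ell_j/10^4$. When $j$ is fixed we write $r$ and $W$ for $r_j$ and $W_j$.

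\smallskip\noindent\emph{Step 2: a small set that will contain $J$.}
Let $Z_j$ be the set of sums $\sum_Pc_PM^{-\ell_j-P-2n_j}$ with integer coefficients $0\le c_P\le M^{3n_j}$, where $P$ runs over a set of integers $\ge3r_j$ with gaps larger than $W_j$. Then $Z_j\subset[0,M^{-\ell_j}]$. Define the compact sets
\[
Z=\sum_{j\ge j_0}Z_j,\qquad\hat J=\Bigl\{\sum_{t\ge1}a_tM^{-t}:a_t\in\{0,1\}\Bigr\}+Z .
\]
Given $N$, the terms with $\ell_j>N$ or $P>N$ add up to at most $M^{-N}$. If $\ell_j\le N$, cover $[1,N]$ by at most $2N/W_j$ intervals of $W_j$ integers. Each contains at most one $P$, and so allows at most $M^{4n_j}$ choices. Hence $Z$ is covered by $2^{N/100}$ intervals of length $M^{-N}$, and $\hat J$ is covered by $2^{1.01N}$ intervals of length $2M^{-N}$. In particular $\HD(\hat J)\le1.01/\log M$.

\smallskip\noindent\emph{Step 3: the perturbation.}
Let $K_j=\bigcup_{p=3r}^{5r}M^p\hat J\subset\R/\Z$. By Step~2 with $N=35r$, this set is covered by $M^{10r}$ arcs of length $2M^{-30r}$. So every arc of length $M^{-10r}$ contains a point at distance more than $M^{-30r}$ from $K_j$. Using such points, cut the circle into arcs of length at most $2M^{-10r}$, which we call \emph{$j$-arcs}. Two points of $K_j$ at distance at most $M^{-30r}$ lie in the same $j$-arc.

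Let $U_j$ be a union of $j$-arcs, to be chosen in Step~6. Mollifying its indicator at scale $M^{-30r}$ gives a smooth function $b_j:\R/\Z\to[0,1]$ that equals this indicator near $K_j$. Let $\langle p\rangle\in\{0,\dots,n_j-1\}$ be the residue of $p$ modulo $n_j$, and put
\[
g_j(x)=\sum_{p=3r}^{4r}M^{-\ell_j-p-2\langle p\rangle}\,b_j(M^px)\prod_{i=1}^W\bigl(1-b_j(M^{p+i}x)\bigr).
\]
Then $0\le g_j\le M^{-\ell_j}$ and $\|g_j\|_{C^k}\le C_kM^{40kr_j-\ell_j}$. Since $r_j/\ell_j\to0$, the function $g$ is $C^\infty$. For $j_0$ large, the $\f_e$ form an IFS on $[0,1]$ with Lipschitz constants below $1/2$, whatever the $U_j$. On $\hat J$ we have $g'=0$ and $g_j\in M^{-2\ell_j}\Z$.

\smallskip\noindent\emph{Step 4: markers.}
Let $y_{t-1}=\f_{w_t}(y_t)$ for $1\le t\le N$, and suppose that $y_1,\dots,y_N\in\hat J$. For $3r\le p\le5r$ we have
\[
M^{p+1}y_{t-1}\equiv M^py_t+w_tM^p\sum_ig_i(y_t)\pmod1 .
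\]
The terms with $\ell_i\le r$ are integers. The others have $\ell_i\ge100r$ and add up to less than $M^{-30r}$. So for each integer $P$, the number $\gamma_P=b_j(M^{P-t}y_t)\in\{0,1\}$ is the same for all $t\in[1,N]$ with $3r\le P-t\le5r$.

Call $P$ a \emph{$j$-marker} if $3r\le P-t\le4r$ for some $t\in[1,N]$, $\gamma_P=1$, and $\gamma_{P+1}=\dots=\gamma_{P+W}=0$. Distinct $j$-markers are more than $W$ apart. Iterating the definition of the maps gives
\begin{equation}\label{exp}
y_0=M^{-N}y_N+\sum_{t=1}^Na(w_t)M^{-t}+\sum_j\ \sum_{P\ j\text{-marker}}c_{j,P}M^{-\ell_j-P-2n_j}.
\end{equation}
Here $c_{j,P}=\sum_tw_tM^{2(n_j-\langle P-t\rangle)}$, the sum being over $t\in[1,N]$ with $3r\le P-t\le4r$. Thus $c_{j,P}\le(r+1)M^{2+2n_j}\le M^{3n_j}$.

Taking $y_N=0$ and inducting on $N$, we see that $\f_w(0)\in\hat J$ for all $w$. Passing to the limit,
\begin{equation}\label{inZ}
\pi\om-\sum_ta(\om_t)M^{-t}\in Z,\qquad J\subset\hat J .
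\end{equation}
This proves the bound on $\HD(J)$. Also $\f_e'=1/M$ on $J$, so $h/\chi=2$.

\smallskip\noindent\emph{Step 5: separation.}
Call $y\in J$ \emph{$j$-good} if, for some $p\in[3r,3.5r]$, we have $b_j(M^py)=1$ and $b_j(M^{p+i}y)=0$ for $1\le i\le W$. We claim that then
\begin{equation}\label{far}
|\f_u(y)-\f_v(y)|\ge M^{-3\ell_j}\qquad\text{for distinct }u,v\in E^n,\ n\le n_j .
\end{equation}
Apply \eqref{exp} to both words with $y_n=y$. The index $P=n+p$ is a $j$-marker for both, and every $t\in[1,n]$ contributes to its coefficient. The residues $\langle P-t\rangle$ are distinct and the letters are digits in base $M^2$, so the two coefficients differ.

Put $\e_0=M^{-\ell_j-P-2n_j}$. The marker $P$ contributes to $\f_u(y)-\f_v(y)$ an amount of modulus between $\e_0$ and $M^{3n_j}\e_0$. The parity terms, the levels below $j$ and the smaller $j$-markers contribute an integer multiple of $M^W\e_0$. The larger $j$-markers and the levels above $j$ contribute at most $\e_0/2$ in modulus. Since $W\ge10n_j$, the total has modulus at least $\e_0/2\ge M^{-3\ell_j}$.

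\smallskip\noindent\emph{Step 6: choice of $U_j$.}
We choose these sets successively. Changing the $U_i$ with $i\ge j$ moves $\pi\om$ by at most $4M^{2-\ell_j}$, and $\pi\om$ stays in $\hat J$. So the $j$-arcs containing the points $M^p\pi\om$, $3r\le p\le5r$, depend only on $\om$ and the earlier choices.

These arcs are distinct with probability tending to one. Indeed, suppose that they coincide for some $p<p'$, and let $\xi=\sum a(\om_t)M^{-t}$. Use \eqref{inZ} and Step~2 with $N=15r$. For one of $2^{0.15r}$ fixed points $\zeta$, the number $(M^{p'}-M^p)(\xi+\zeta)$ is then within $3M^{-10r}$ of an integer.

Fix $p,p',\zeta$ and all digits of $\xi$ outside $(p,p+r]$. Take two choices of the remaining digits whose last difference is at $t$. They give values that differ by $M^{p-t}$ times an integer congruent to $\pm1$ modulo $M$. This difference is at distance at least $M^{-r}$ from $\Z$, so at most one choice qualifies. The probability of a coincidence is therefore at most $(2r+1)^22^{-0.85r}$.

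Now include each $j$-arc in $U_j$ independently with probability $1/W$. If the arcs above are distinct, the numbers $b_j(M^p\pi\om)$ are independent. In a run of $2W$ consecutive indices, with probability at least $1/16$ exactly one of these numbers equals $1$ and its index lies in the first half. There are at least $r/(4W)-1$ disjoint such runs in $[3r,3.5r]$, and $r_j/W_j\to\infty$. By Fubini's theorem we can choose the $U_j$ so that $\mu\{y\text{ is }j\text{-good}\}\to1$.

For large $n$, take $j$ with $3\ell_j\log M<L(n)\le3\ell_{j+1}\log M$. Then $n\le n_j$ and $2^{-L(n)}\le M^{-3\ell_j}$, so \eqref{far} finishes the proof.
\end{proof}

These systems have no exact overlaps. If $\f_u=\f_v$ on $J$ with $u\neq v$, then $|u|=|v|$ by comparing derivatives, and $\Delta_n$ vanishes for all $n\ge|u|$. So the series in Theorem~\ref{sep} cannot be replaced by the qualitative condition conjectured in \cite{AKT}, which does suffice for similarities.

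\section{Dimension and multifractal analysis of $C^\infty$ systems}\label{app}

\subsection{Gibbs states under exponential separation}
Call $S$ \emph{exponentially separated} if there is $c>0$ such that, for infinitely many $N$, we have $\|\f_u-\f_v\|_\infty\ge c^N$ for all distinct $u,v\in E_A^N$ with the same last letter. For a $C^\infty$ system,
\begin{equation}\label{ck}
\|\f_w^{(k)}\|\le C_k\|\f_w'\|\qquad(k\ge1).
\end{equation}
This follows by induction on $k$ from $\log|\f_w'|=\sum_t\log|\f_{w_t}'|\circ\f_{w_{t+1}\dots w_n}$.

For analytic IFSs and Bernoulli measures, the next theorem is due to Rapaport \cite{Ra}, who also used Taylor polynomials on small cylinders.

\begin{thm}\label{smooth}
Let $S$ be an exponentially separated $C^\infty$ system with infinite limit set. Then $\HD(\mu)=\min\{1,h/\chi\}$ for every Gibbs state.
\end{thm}

\begin{proof}
We first show that $\mu(I)\le C|I|^\delta$ for some $\delta>0$ and all intervals $I$. By \eqref{two} and \eqref{bd}, there is $q$ such that, whenever $\|\f_w'\|\ge C|I|$, some admissible extension $wv$ with $|v|=q$ has $\f_{wv}(X)\cap I=\emptyset$. By (G1), this extension has conditional probability bounded below. The argument can be repeated a number of times comparable to $\log(1/|I|)$, which gives the bound. The same bound holds for every $\nu_z$, since $\nu_z\le C\mu$.

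Fix $k$ with $\lambda^{k/4}<c$, and fix a small $\e>0$. Let $N$ be a large length at which separation holds, and put $n=\lfloor\e N\rfloor$ and $t=\lambda^{N/8}$. Let $z\in E_A^{N-n}$, and let $u\ne v\in E^n$ with $uz$ and $vz$ admissible. On $I=\f_z(X)$ we have $\sup|\f_u-\f_v|\ge c^N$. By \eqref{ck}, $\f_u-\f_v$ is within $C_k\lambda^{kN/2}$ of a polynomial $Q$ of degree less than $k$ on $I$.

Suppose that $x\in I$ is at distance at least $t|I|$ from the real parts of all roots of $Q$. Factoring $Q$ gives $|Q(x)|\ge(t/2)^k\sup_I|Q|$. For large $N$ it follows that $|\f_u(x)-\f_v(x)|\ge\lambda^{kN/2}$. The excluded points have $\mu^z$-measure $O_k(t^\delta)$. Summing over $u,v$ and averaging over $z$,
\[
\tm\{\Delta_n<\lambda^{kN/2}\}\le C_k|E|^{2\e N}\lambda^{\delta N/8}.
\]
This tends to zero if $\e$ is small, so Theorem~\ref{sep}(b) applies.
\end{proof}

\subsection{Typical systems}
Fix $E$ with $|E|\ge2$. Let $\mathcal S$ be the space of $C^\infty$ IFSs that map $X$ into its interior, with the $C^\infty$ topology. The idea of detecting separation through $\f_w''/\f_w'$ comes from \cite{BKT}; see also \cite{Ka}.

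\begin{thm}\label{generic}
The hypotheses of Theorem~\ref{smooth} hold on an open and dense subset of $\mathcal S$.
\end{thm}

\begin{proof}
The limit set is infinite if two maps have different fixed points, which is an open and dense condition. Put $\mathcal N_w=\f_w''/\f_w'$. With $z_t=w_{t+1}\dots w_n$,
\begin{equation}\label{coc}
\mathcal N_w=\sum_{t=1}^n(\mathcal N_{w_t}\circ\f_{z_t})\,\f_{z_t}' .
\end{equation}
By \eqref{ck}, the $t$-th term is $O(\lambda^{|z_t|})$ in every $C^k$ norm, locally uniformly in $\mathcal S$. In a smooth finite-dimensional family of systems, the chain rule gives the same bound for the parameter derivatives of this term, since $\lambda$ strictly exceeds all $|\f_e'|$.

Let $\mathcal U_k$ be the set of systems for which $\max_{j\le k}|(\mathcal N_u-\mathcal N_v)^{(j)}(x)|$ is bounded away from zero, over all $x\in X$ and all words $u,v$ with different last letters. By \eqref{coc}, $\mathcal U_k$ is open.

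Its members are exponentially separated. Indeed, write two distinct words of length $N$ as $uz$ and $vz$, with $u,v$ as above. Taylor's formula gives $\sup_{\f_z(X)}|\mathcal N_u-\mathcal N_v|\ge c|\f_z(X)|^k$. Since
\[
\mathcal N_{uz}-\mathcal N_{vz}=((\mathcal N_u-\mathcal N_v)\circ\f_z)\,\f_z',
\]
we get $\|\f_{uz}-\f_{vz}\|_{C^2}\ge c_1^N$. Interpolating with the uniform $C^3$ bound \eqref{ck} gives $\|\f_{uz}-\f_{vz}\|_\infty\ge c_2^N$.

It remains to show that $\bigcup_k\mathcal U_k$ is dense. Fix $S\in\mathcal S$ and an integer $d$ with $2d>d_0:=1+2\log|E|/\log(1/\lambda)$. Let $V$ be the span of $\cos mx$ and $\sin mx$ for $1\le m\le d$. The map $\phi\mapsto(\phi^{(i)}(y))_{0\le i<2d}$ is an isomorphism from $V$ onto $\R^{2d}$, with inverse bounded uniformly in $y$.

Let $k$ and $\Omega$ be large. For $\phi\in V$, let $\Phi\in V$ satisfy $\Phi^{(k+2)}=\phi$, and put $\psi_\phi(x)=\Omega^{-k-2}\Phi(\Omega x)$. Consider the systems $\{\f_e+\psi_{\phi_e}\}$ for $(\phi_e)\in V^E$ near $0$. For $x\in X$ and $u,v$ with different last letters, define on this parameter space
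\[
F_{x,u,v}=\bigl(\Omega^{-i}(\mathcal N_u-\mathcal N_v)^{(k+i)}(x)\bigr)_{0\le i<2d}.
\]

Let $e$ be the last letter of $u$, and differentiate \eqref{coc} at $S$ in the direction that adds $\psi$ to $\f_e$. The variation of $\mathcal N_e$ is $(\psi'/\f_e')'$. The variation of $\f_z$ involves no derivative of $\psi$. So the variation of $\mathcal N_w^{(j)}(x)$ is
\[
\sum_{t:\,w_t=e}\frac{\psi^{(j+2)}(\f_{z_t}(x))}{\f_e'(\f_{z_t}(x))}\,\f_{z_t}'(x)^{j+1}+O_j(\|\psi\|_{C^{j+1}}).
\]
A term with $z_t$ empty occurs for $u$ and not for $v$. Hence the $i$-th coordinate of the derivative of $F_{x,u,v}$ in the direction $\phi_e=\phi$ is
\[
\frac{\phi^{(i)}(\Omega x)}{\f_e'(x)}+O_d(\lambda^k\|\phi\|)+O_{d,k}(\|\phi\|/\Omega).
\]
Choose first $k$ and then $\Omega$ large. This derivative is then invertible, uniformly in $x,u,v$. The second parameter derivatives are uniformly bounded. So in a fixed small neighbourhood of $0$, the set $\{|F_{x,u,v}|\le2\e\}$ has Lebesgue measure $O(\e^{2d})$.

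By \eqref{coc}, $F_{x,u,v}$ is Lipschitz in $x$ and is determined up to $O(\lambda^m)$ by the last $m$ letters of $u$ and $v$. So these functions have an $\e$-net of cardinality $O(\e^{-d_0})$. The parameters with $\inf_{x,u,v}|F_{x,u,v}|\le\e$ therefore have measure $O(\e^{2d-d_0})$. Letting $\e\to0$, we see that almost every small parameter gives a system in $\mathcal U_{k+2d}$.
\end{proof}

\subsection{Bowen's formula and multifractal analysis over $J$}
Let $\tilde\zeta(\om)=\log|\f_{\om_1}'(\pi\sg\om)|$, and let $P(t)$ be the pressure of $t\tilde\zeta$.

\begin{cor}
Under the hypotheses of Theorem~\ref{smooth}, and so on an open and dense subset of $\mathcal S$,
\[
\HD(J)=\min\bigl\{1,\inf\{t\ge0:P(t)\le0\}\bigr\}.
\]
The same holds for an infinite, finitely primitive system on the line that satisfies the conditions of \cite[Section 4.2]{MU} other than the open set condition, provided its sufficiently large finite subsystems satisfy those hypotheses.
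\end{cor}

\begin{proof}
Covering by cylinders gives the upper bound. For a finite system with $P(t_0)=0$, the Gibbs state of $t_0\tilde\zeta$ has $h/\chi=t_0$, so Theorem~\ref{smooth} gives the lower bound. For an infinite system, $P(t)$ is the supremum of the pressures of its finite subsystems \cite[Theorem 2.1.5]{MU}, and the lower bound follows from the finite case.
\end{proof}

Now let $E$ be finite, and let $\tm$ be the Gibbs state of a H\"older potential $\tilde f$ of zero pressure. As in \cite{RU}, define $T(q)$ by requiring that $q\tilde f+T(q)\tilde\zeta$ have zero pressure. Let $\tm_q$ be the Gibbs state of this potential, and put $\alpha(q)=\int\tilde f\,d\tm_q/\int\tilde\zeta\,d\tm_q$. The deduction below follows the one given by Barral and Feng \cite{BF} for self-similar measures.

\begin{cor}
Under the hypotheses of Theorem~\ref{smooth}, if $0<q\le1$ and $q\alpha(q)+T(q)\le1$, then
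\[
\HD\Bigl\{x\in J:\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\alpha(q)\Bigr\}=q\alpha(q)+T(q).
\]
\end{cor}

\begin{proof}
Partition $E_A^\infty$ into cylinders with $\rho(w)=k+O(1)$. Since $q\le1$, summing over the dyadic intervals $I$ of level $k$ gives
\[
\sum_I\mu(3I)^q\le C\sum_w\tm[w]^q\le C2^{kT(q)}\sum_w\tm_q[w]=C2^{kT(q)}.
\]
Hence, for every $a\ge0$, the points where $\mu$ has lower local dimension at most $a$ form a set of dimension at most $qa+T(q)$. This gives the upper bound.

By Theorem~\ref{smooth}, $\mu_q=\tm_q\circ\pi^{-1}$ has dimension $q\alpha(q)+T(q)$. So it gives measure zero to each of these sets with $a<\alpha(q)$. Comparing balls with the cylinders they contain and using Birkhoff's theorem, we see that the upper local dimension of $\mu$ is at most $\alpha(q)$ at $\mu_q$-almost every point. The level set therefore has full $\mu_q$-measure, which gives the lower bound.
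\end{proof}

\end{document}
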